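\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\Om}{\Omega}
\newcommand{\nz}{\nabla_0}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}_0}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The minimal surface equation in the Heisenberg group]{Regularity for the minimal surface equation in the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}

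\keywords{minimal surface equation, interior gradient estimate, Heisenberg group}

\begin{abstract}
We prove an interior gradient estimate of Bombieri--De Giorgi--Miranda type for the equation
$$\sum_{i=1}^{2n}X_i\Big((1+|\nz u|^2)^{-\frac12}X_iu\Big)=0$$
in every Heisenberg group $\Hn$, $n\ge1$. It follows that all local minimizers of the area functional among functions of bounded variation are $C^\infty$. This carries the interior regularity theory of stationary quasilinear equations in $\Hn$ to the endpoint $p=1$, where uniform ellipticity is lost. For $n\ge2$ the estimate has the sharp exponential form.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions of the minimal surface equation
\begin{equation}\label{maineq}
\sum_{i=1}^{2n}X_i\bigg(\frac{X_iu}{\sqrt{1+|\nz u|^2}}\bigg)=0
\end{equation}
in an open subset $\Om$ of the Heisenberg group $\Hn$. We write points as $x=(x',z)\in\R^{2n}\times\R$ and put $Jx'=(-x_{n+1},\dots,-x_{2n},x_1,\dots,x_n)$. The left-invariant vector fields and the horizontal gradient are
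$$X_i=\partial_i+\tfrac12(Jx')_i\,\partial_z,\qquad Z=\partial_z,\qquad \nz u=(X_1u,\dots,X_{2n}u).$$
The Carnot--Carath\'eodory distance is denoted by $d$, and its balls by $B(x,r)$.

Equation \eqref{maineq} is the stationary case, with $p=1$, of the equation
\begin{equation}\label{plap}
\partial_tu=\sum_{i=1}^{2n}X_i\Big((1+|\nz u|^2)^{\frac{p-2}2}X_iu\Big),
\end{equation}
which Capogna, Citti and Garofalo \cite{CCG} studied for $p\ge2$. It is the Euler--Lagrange equation of $\int\sqrt{1+|\nz u|^2}$, the horizontal area of the graph of $u$ in $\Hn\times\R$. For $u\in L^1_{loc}(\Om)$ and an open set $\omega\Subset\Om$, this area is defined by
$$\A(u,\omega)=\sup\Big\{\int_\omega\Big(\phi_0+u\sum_{i=1}^{2n}X_i\phi_i\Big)dx:\ \phi\in C^1_0(\omega,\R^{2n+1}),\ |\phi|\le1\Big\}.$$
We call $u$ a \emph{local minimizer} if, for every such $\omega$, the area $\A(u,\omega)$ is finite and $\A(u,\omega)\le\A(v,\omega)$ whenever $v-u$ has compact support in $\omega$. These are the solutions that the direct method produces, see \cite{FSSC,GN}. A priori the $X_iu$ are only measures, and $u$ may jump across a hypersurface. We prove that this never happens.

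\begin{thrm}\label{main1}
Let $n\ge1$. Every local minimizer in $\Om\subset\Hn$ agrees almost everywhere with a $C^\infty$ solution of \eqref{maineq}.
\end{thrm}

The theorem rests on the following a priori estimate, which occupies most of the paper.

\begin{thrm}\label{main2}
Let $n\ge1$ and $M\ge0$. Let $u$ be a smooth solution of \eqref{maineq} in $B(x_0,r)$, with $u\le u(x_0)+Mr$ there. Then
$$|\nz u(x_0)|+r|Zu(x_0)|\le C(n,M).$$
If $n\ge2$, one can take $C(n,M)=e^{C(n)(1+M)}$.
\end{thrm}

Functions of $x'$ alone solve \eqref{maineq} exactly when they solve the Euclidean minimal surface equation. Finn's examples \cite{Finn} therefore show that the exponential dependence on $M$ cannot be improved. We record two further consequences.

\begin{cor}\label{dirichlet}
Let $\Om\subset\Hn$ be bounded, smooth and uniformly convex in the Euclidean sense. For every $\varphi\in C(\partial\Om)$ there is exactly one solution $u\in C^\infty(\Om)\cap C(\overline\Om)$ of \eqref{maineq} with boundary values $\varphi$.
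\end{cor}

\begin{cor}\label{liouville}
If $u$ is a local minimizer in $\Hn$ and $u(x)\le C(1+d(x,0))$, then $u$ is an affine function of $x'$. In particular, entire solutions that are bounded on one side are constant.
\end{cor}

For $p>1$, gradient regularity in $\Hn$ goes back to Capogna \cite{Cap}, who treated $p=2$. The stationary problem was solved for all $1<p<\infty$ by Zhong \cite{Zhong} and Mukherjee--Zhong \cite{MZ}, and for vector fields of step two by Citti--Mukherjee \cite{CM}. For the parabolic problem see \cite{CCG,CCZ} and the survey \cite{CCZ2}. All these works use that the eigenvalues of the linearized equation have bounded ratio. For \eqref{maineq} this ratio is $1+|\nz u|^2$.

The results closest to ours are Zhong's Hilbert--Haar theorem \cite{Zhong} and the work of Capogna, Citti and Manfredini \cite{CCM1,CCM2} on flows of graphs over Carnot groups. There the gradient is bounded by barriers and the maximum principle, starting from regular boundary data on a convex domain. To our knowledge no interior gradient bound for \eqref{maineq}, and no regularity theorem for its general minimizers, was available. For minimal intrinsic graphs in $\Hn$, $n\ge2$, smoothness is proved in \cite{CCM3} for a class of solutions assumed to be Lipschitz. In $\mathbb H^1$ there are area minimizing surfaces of low regularity \cite{Rit}.

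In Euclidean space Theorem \ref{main2} is due to Finn \cite{Finn} in the plane, and to Bombieri, De Giorgi and Miranda \cite{BDM} in general. Shorter proofs were given in \cite{Tr,Kor}. These higher dimensional proofs use that $\log\sqrt{1+|\nabla u|^2}$ is subharmonic on the graph. In $\Hn$ this is false, because of terms that contain $Zu$.

When $n\ge2$ we control these terms and prove a Sobolev inequality on the graph, in the spirit of \cite{MS}. The proof is then completed with ideas of \cite{BDM,BG}. When $n=1$, the horizontal distribution on a steep graph is nearly integrable, and our proof of that Sobolev inequality breaks down. We use instead Korevaar's cutoff \cite{Kor} and an explicit vector field with positive weighted divergence. This argument is reminiscent of the Jerison--Lee identity \cite{JL}.

Section \ref{S:prelim} fixes notation and derives the differentiated equations. Section \ref{S:cacc} contains the Caccioppoli and Sobolev inequalities. Theorem \ref{main2} is proved in Section \ref{S:n2} for $n\ge2$ and in Section \ref{S:n1} for $n=1$. Theorem \ref{main1} and the corollaries are deduced in Section \ref{S:main}.

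We leave two questions open. For $n=1$ we do not obtain the exponential dependence on $M$. We also do not treat the evolution equation \eqref{plap} with $p=1$.

\section{Preliminaries}\label{S:prelim}

We use the following known facts. Part (i) is from \cite{Cap}, see also \cite[Section 1]{CM}. Part (ii) is from \cite{Zhong}, see also \cite[Section 2.2]{CCZ2}. Sobolev spaces are the horizontal ones.

\begin{thrm}\label{known}
Let $f\in C^\infty(\R^{2n})$ satisfy $Df(0)=0$ and $K^{-1}I\le D^2f\le KI$. Consider the equation $\sum_iX_i(\partial_if(\nz u))=0$.
\begin{itemize}
\item[(i)] Weak solutions in $W^{1,2}_{loc}$ are smooth. There are $C,\gamma>0$, depending only on $n$ and $K$, such that for $\rho\le r$
$$\operatorname*{osc}_{B(x,\rho)}\nz u\le C(\rho/r)^\gamma\big(1+\sup_{B(x,r)}|\nz u|\big).$$
\item[(ii)] Let $\Om$ be as in Corollary \ref{dirichlet} and $\varphi\in C^2(\overline\Om)$. The solution with $u-\varphi\in W^{1,2}_0(\Om)$ satisfies $|\nz u|\le C$ in $\Om$, where $C$ depends only on $n$, $\Om$ and $\varphi$.
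\end{itemize}
\end{thrm}

On any given ball, $\sqrt{1+|\xi|^2}$ agrees with such an $f$. Hence (i) applies to weak solutions of \eqref{maineq} with bounded horizontal gradient, and (ii) produces such solutions.

We also use the Sobolev inequality $\|f\|_{qQ/(Q-q)}\le C\|\nz f\|_q$, for $1\le q<Q$ and compactly supported $f$, in a Carnot group of homogeneous dimension $Q$ \cite{VSC}. For $\Hn$ one has $Q=2n+2$.

Finally, we recall a standard iteration lemma \cite[Lemma 6.1]{Giu}. If $\varphi\ge0$ is bounded on $[r_0,r_1]$, then
\begin{equation}\label{iter}
\begin{gathered}
\varphi(r)\le\tfrac34\varphi(R)+K(R-r)^{-\gamma}\quad\text{for all }r_0\le r<R\le r_1\\
\text{implies}\qquad\varphi(r_0)\le C(\gamma)K(r_1-r_0)^{-\gamma}.
\end{gathered}
\end{equation}

Let $D_r$ be the Euclidean ball of radius $r$ centered at the origin. In the rest of this section, and in Sections \ref{S:cacc}--\ref{S:n1}, $u$ is a smooth solution of \eqref{maineq} near $\overline{D_3}$. The equation is invariant under $u\mapsto\e^{-1}u(x_0\,\delta_\e x)+c$, where $\delta_\e(x',z)=(\e x',\e^2z)$. So for Theorem \ref{main2} it is enough to estimate $|\nz u(0)|+|Zu(0)|$ when
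\begin{equation}\label{norm}
u(0)=0,\qquad u\le M\ \text{ in }D_3.
\end{equation}
We will say explicitly when \eqref{norm} is assumed.

By a \emph{field} we mean a map with values in $\R^{2n}$, and we write $\dv\xi=\sum X_i\xi_i$. Set
$$W=\sqrt{1+|\nz u|^2},\qquad\nu=\frac{\nz u}W,\qquad\tau=J\nu,\qquad g=I-\nu\otimes\nu,$$
$$\ip\xi{\xi'}=g\xi\cdot\xi',\qquad\|\xi\|^2=\ip\xi\xi,\qquad d\sigma=W\,dx,\qquad\Div\xi=W^{-1}\dv(Wg\xi).$$
Thus $\int f\Div\xi\,d\sigma=-\int\ip{\nz f}\xi\,d\sigma$ for compactly supported $f$. We have $\|\xi\|\le|\xi|\le W\|\xi\|$ and
$$\ip\tau\xi=\tau\cdot\xi,\qquad\ip{\nz u}\xi=W^{-1}\nu\cdot\xi,\qquad\|\nz u\|^2=\|\tau\|^2=1-W^{-2}.$$
The higher derivatives of $u$ enter through
$$a=\nz\log W,\qquad\al=\frac{Zu}W,\qquad\beta=\frac{\nz Zu}W,\qquad|h|^2=W^{-2}\sum_{i,j,k,l}g_{ij}g_{kl}\,X_iX_ku\,X_jX_lu.$$
Note that $\nz\al=\beta-\al a$. If $N=(\nu,-1/W)$ is the horizontal unit normal to the graph, then $|h|^2=\sum_k\|\nz N_k\|^2$. The linearization of \eqref{maineq} is $Lf=\dv(W^{-1}g\nz f)$. For a constant vector $e$ we write $X_e=\sum e_iX_i$, so that $[X_e,X_{e'}]=(Je\cdot e')Z$.

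\begin{lemma}\label{identities}
For every constant vector $e$,
\begin{gather}
\Div\nz u=0,\quad\Div\tau=-n\al,\quad\Div e=-\al\,e\cdot\tau,\quad\Div\beta=\ip a\beta,\label{id1}\\
L(X_eu)=\ip{J^Te}{2\beta-2\al a-\al^2\tau},\label{id2}\\
\Div a=|h|^2+\|a+\al\tau\|^2-2\ip\tau\beta.\label{id3}
\end{gather}
\end{lemma}

\begin{proof}
The first identity is \eqref{maineq}, and the second follows from $\dv(J\nz f)=-nZf$. The commutation relation gives $\sum_i\nu_iX_i\nz u=W(a+\al\tau)$. Since $X_i\nu=W^{-1}gX_i\nz u$ and $\dv\nu=0$, we get $\dv(ge)=-\ip e{a+\al\tau}$. This is the third identity. Next, for any $f$,
\begin{equation}\label{LDiv}
\Div(W^{-1}\nz f)=Lf+W^{-1}\ip a{\nz f}.
\end{equation}
With $f=e\cdot x'$ this gives $WL(e\cdot x')=-\ip e{2a+\al\tau}$.

The right-invariant vector fields $Z$ and $X_e-(J^Te\cdot x')Z$ commute with every $X_i$. Hence $L$ annihilates $Zu$ and $X_eu-(J^Te\cdot x')Zu$. The first fact and \eqref{LDiv} give the last identity in \eqref{id1}. The second fact and the product rule give \eqref{id2}.

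Finally, the chain rule gives $LW=|h|^2+\sum_k\nu_kL(X_ku)$, and $J^T\nu=-\tau$. Since $\Div a=LW+\|a\|^2$ by \eqref{LDiv}, we obtain \eqref{id3}.
\end{proof}

\begin{lemma}\label{curv}
One has
\begin{equation}\label{hlow}
|h|^2\ge\tfrac12\big(n-1+W^{-2}\big)\al^2,\qquad\|a\|\le W|h|.
\end{equation}
If $n=1$, then also
\begin{equation}\label{hup}
W|h|\le C\big(\|a\|+|\al|+|h|\big).
\end{equation}
\end{lemma}

\begin{proof}
The antisymmetric part of the matrix $(X_iX_ku)$ is $\frac12Zu\,J^T$. Its contribution to $|h|^2$ is $\frac14\al^2\operatorname{tr}(gJgJ^T)=\frac12\al^2(n-|\nu|^2)$. The second inequality in \eqref{hlow} holds because $\nz(1/W)=-a/W$.

For \eqref{hup} we may assume $W\ge2$. Fix a point, put $v_1=\nu/(|\nu|W)$ and $v_2=\tau/|\nu|$, and regard these as constant vectors. Then $g=v_1\otimes v_1+v_2\otimes v_2$ at that point. So $|h|^2=\sum h_{ij}^2$, where $h_{ij}=W^{-1}X_{v_i}X_{v_j}u$. Now $h_{i1}=a\cdot v_i/(|\nu|W)$ and $h_{12}-h_{21}=\al/W$. The equation says that $h_{11}+h_{22}=0$. These relations prove \eqref{hup}.
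\end{proof}

We localize on the sets $U_r=D_r\cap\{|u|<r\}$. For $\frac14\le r<R\le2$, a product of a function of $|x|$ and a function of $|u|$ gives a cutoff $\eta\in C_0^\infty(U_R)$ with $0\le\eta\le1$, $\eta=1$ on $U_r$ and $\|\nz\eta\|\le C/(R-r)$. Moreover,
\begin{equation}\label{area}
\sigma(U_2)\le C(n).
\end{equation}
To see this, test \eqref{maineq} with $\chi\max(-2,\min(u,2))$, where $0\le\chi\in C_0^\infty(D_3)$ equals $1$ on $D_2$. This gives $\int_{U_2}(W-W^{-1})\,dx\le2\int|\nz\chi|\,dx$.

\section{Caccioppoli and Sobolev type inequalities}\label{S:cacc}

As in the curvature-dimension inequality of Baudoin and Garofalo \cite{BaG}, we combine horizontal and vertical derivatives by means of a free parameter. For $\gamma\ge1$ put
$$\Psi_\gamma=\big(\gamma^2W^2+(Zu)^2\big)^{1/2},\qquad\Psi=\Psi_1,\qquad d\mu=W^{-1}dx.$$
Then $\Psi^{s-2}(1+\al^2)\,d\sigma=\Psi^s\,d\mu$.

\begin{lemma}\label{cacc}
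There is an absolute constant $C$ such that, for all $q\ge0$, $\gamma\ge1$ and all Lipschitz $\eta\ge0$ with compact support in $D_3$,
\begin{multline*}
\int\Psi_\gamma^q\eta^2\Big[q(\gamma^2+\al^2)\|\nz\log\Psi_\gamma\|^2+\gamma^2\big(|h|^2+\|a+\al\tau\|^2\big)\Big]d\sigma\\
\le C\int\Psi_\gamma^q\Big[(\gamma^2+\al^2)\|\nz\eta\|^2+\gamma^4\eta^2\Big]d\sigma.
\end{multline*}
\end{lemma}

\begin{proof}
Let $\xi=\gamma^2a+\al\beta=(\gamma^2+\al^2)\nz\log\Psi_\gamma$. By \eqref{id1}, $\Div(\al\beta)=\|\beta\|^2$. So \eqref{id3} gives
$$\Div\xi\ge\tfrac12\|\beta\|^2+\gamma^2\big(|h|^2+\|a+\al\tau\|^2\big)-2\gamma^4.$$
Multiply by $\Psi_\gamma^q\eta^2$ and integrate by parts. The derivative of $\Psi_\gamma^q$ produces the first term on the left in the statement. The derivative of $\eta^2$ produces a term bounded by $\Psi_\gamma^q$ times
$$2\eta\|\nz\eta\|\big(\gamma^2\|a+\al\tau\|+\gamma^2|\al|+|\al|\|\beta\|\big).$$
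Young's inequality finishes the proof.
\end{proof}

The next lemma is related to the Poincar\'e inequality on intrinsic graphs of \cite{CMPS}. Here no Lipschitz bound is assumed, and the curvature term takes its place.

\begin{lemma}\label{sob2}
Let $n\ge2$ and $\theta=1+\frac2{2n+1}$. For $f\in C_0^\infty(D_3)$,
$$\Big(\int|f|^{2\theta}d\sigma\Big)^{1/\theta}\le C(n)\,E,\qquad E=\int\big(\|\nz f\|^2+(1+|h|^2)f^2\big)d\sigma.$$
\end{lemma}

\begin{proof}
Take a finite smooth partition $\sum\chi_i^2=1$ of the sphere $S^{2n}$. Since $\|\nz(\chi_i\circ N)\|\le C|h|$, it is enough to treat the functions $(\chi_i\circ N)f$. So we may assume that, on the support of $f$, either $W\le C$ or $\nu\cdot e\ge c$ for a fixed unit vector $e$. Here $c,C$ depend only on $n$.

In the first case the claim follows from the Sobolev inequality of $\Hn$ and interpolation with $L^2$, because $\theta\le\frac{n+1}n$. In the second case, a unitary rotation of $x'$ lets us assume that $X_1u\ge cW$ on the support of $f$.

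Let $\tilde z=z+\frac12x_1x_{n+1}$. In the coordinates $(x',\tilde z)$ one has $X_1=\partial_{x_1}$. Hence
$$\Pi=(x_2,\dots,x_{2n},\tilde z,u)$$
is a local diffeomorphism near the support of $f$, and its Jacobian $X_1u$ is comparable to $W$. Consider the vector fields
$$Y_0=\frac{X_1}{X_1u},\qquad Y_j=X_j-\frac{X_ju}{X_1u}X_1\quad(j\ne1,n+1).$$
They satisfy $|Y_jf|\le C\|\nz f\|$. The map $\Pi$ sends $Y_0$ to $\partial_u$, and $Y_j$ to $\partial_j+\frac12(Jx')_j\partial_{\tilde z}$. On each slice $\{x_{n+1}=t\}$, these images form the horizontal frame $\nabla'$ of $\mathbb H^{n-1}\times\R$. This is a Carnot group of homogeneous dimension $2n+1$.

Define $F(w)=\big(\sum_{\Pi(x)=w}f(x)^2\big)^{1/2}$. Locally $F$ is the norm of a smooth vector valued function. So it is Lipschitz with compact support, and the area formula gives
$$\int|f|^{2\theta}d\sigma\le C\int F^{2\theta},\qquad\int|\nabla'F|^2\le CE.$$
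Let $G(t)$ be the integral of $F^2$ over the slice $\{x_{n+1}=t\}$. The inequalities of H\"older and Sobolev on each slice give
$$\int F^{2\theta}\le C(\sup G)^{\theta-1}\int|\nabla'F|^2.$$

It remains to show that $\sup G\le CE$. The vector field $Y=X_1u\,X_{n+1}-X_{n+1}u\,X_1$ has divergence $-Zu$, and $|Yf|\le W\|\nz f\|$. For $\chi\in C^1(\R)$ with $|\chi|\le1$ we therefore have
$$\Big|\int\chi'G\,dt\Big|=\Big|\int f^2\,Y\big(\chi(x_{n+1})\big)\,dx\Big|\le\int\big(2|f|\|\nz f\|+|\al|f^2\big)d\sigma\le CE.$$
The last step uses $\al^2\le2|h|^2$, from \eqref{hlow}. Thus $G$ has total variation at most $CE$, and the claim follows.
\end{proof}

For $n=1$ we have a weaker inequality, with $dx$ in place of $d\sigma$ on the left.

\begin{lemma}\label{sob1}
Let $n=1$. For $f\in C_0^\infty(D_3)$,
$$\Big(\int f^4\,dx\Big)^{1/2}\le C\int\big(\|\nz f\|^2+W^2|h|^2f^2\big)d\sigma.$$
\end{lemma}

\begin{proof}
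For $\xi\in\R^2$ consider the quadratic form
$$G_\xi(v)=(1+|\xi|^2)^{-1/2}\big(|v|^2+(J\xi\cdot v)^2\big).$$
It has determinant one, and $\|\nz f\|^2d\sigma=G_{\nz u}(\nz f)\,dx$. The group $SL_2(\R)$ acts on $\mathbb H^1$ by volume preserving automorphisms. Hence $\|f\|_4^2\le C\int G_\xi(\nz f)\,dx$ for every constant $\xi$, with $C$ independent of $\xi$.

Give the $\xi$-plane the metric $|d\xi|^2-(\xi\cdot d\xi)^2/(1+|\xi|^2)$. This is the hyperbolic plane, and the dual metric is $I+\xi\otimes\xi$. For fixed $v\ne0$, differentiation and the Cauchy--Schwarz inequality show that $\log G_\xi(v)$ is $3$-Lipschitz in $\xi$ for this metric.

Take a smooth partition $\sum\chi_j^2=1$ of the hyperbolic plane, subordinate to unit balls with centers $\xi_j$, and with $\sum|d\chi_j|^2\le C$. Put $f_j=\chi_j(\nz u)f$. Then
$$\|f\|_4^2\le\sum\|f_j\|_4^2\le C\sum\int G_{\xi_j}(\nz f_j)\,dx\le C\sum\int\|\nz f_j\|^2d\sigma.$$
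Finally, $\sum_j\|\nz(\chi_j(\nz u))\|^2\le C\sum_{k,l}g_{kl}\ip{\nz X_ku}{\nz X_lu}=CW^2|h|^2$.
\end{proof}

A Moser iteration now reduces Theorem \ref{main2} to an integral bound.

\begin{prop}\label{moser}
Let $s_*=4$ if $n=1$, and $s_*=3(n+1)$ if $n\ge2$. For every $s>s_*$,
$$\sup_{U_{1/4}}\Psi^{s-s_*}\le C(n,s)\int_{U_{1/2}}\Psi^s\,d\mu.$$
\end{prop}

\begin{proof}
Let $\eta$ be a cutoff for $U_r\subset U_R$. We use Lemma \ref{cacc} with $\gamma=1$ and $q=s-2$.

If $n=1$, apply Lemma \ref{sob1} and \eqref{hup} to $f=\eta\Psi^{(s-2)/2}$. If $n\ge2$, apply the Sobolev inequality of $\Hn$ to $f=\eta\Psi^{(s-3)/2}$, and note that $|\nz f|^2dx\le\Psi\|\nz f\|^2d\sigma$. Since $d\mu\le dx$, in both cases we get
$$\Big(\int_{U_r}\Psi^{\kappa(s-l)}d\mu\Big)^{1/\kappa}\le\frac{Cs^2}{(R-r)^2}\int_{U_R}\Psi^s\,d\mu.$$
Here $\kappa=\frac{n+1}n$, while $l=2$ for $n=1$ and $l=3$ for $n\ge2$.

Set $s_0=s$ and $s_{j+1}=\kappa(s_j-l)$, so that $s_j-s_*=\kappa^j(s-s_*)$. Let $I_j$ be the integral of $\Psi^{s_j}d\mu$ over $U_{r_j}$, where $r_j=\frac14(1+2^{-j})$. Then $I_{j+1}^{1/\kappa}\le C^{j+1}I_j$, and so $I_j^{1/\kappa^j}\le CI_0$. Let $j\to\infty$.
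\end{proof}

\section{The gradient estimate for $n\ge2$}\label{S:n2}

In this section $n\ge2$, $q_1=3n+2$, and all constants depend only on $n$. We first remove the vertical derivative from the right-hand side of the Caccioppoli inequality. This is the analogue of the main step in \cite{Zhong}.

\begin{lemma}\label{cacc2}
For $0\le q\le q_1$ and $\frac12\le r<R\le2$,
$$\int_{U_r}\Psi^q\big(\al^2+|h|^2+\|a\|^2\big)d\sigma\le\frac C{(R-r)^{q_1+2}}\int_{U_R}W^q\,d\sigma.$$
\end{lemma}

\begin{proof}
Call the left-hand side $\varphi(r)$. Apply Lemma \ref{cacc} with $\gamma=K/(R-r)$, where $K\ge2$, and divide by $\gamma^2$. Since $\al^2\le2|h|^2$, we get
$$\varphi(r)\le C\int_{U_R}\Psi_\gamma^q\big(K^{-2}\al^2+\gamma^2\big)d\sigma,$$
with $C$ independent of $K$. Where $|\al|\ge K\gamma$, the integrand is at most $2^{q+1}K^{-2}\Psi^q\al^2$. Elsewhere it is at most $2(2K\gamma)^q\gamma^2W^q$. For a large $K=K(n)$ this gives
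$$\varphi(r)\le\tfrac34\varphi(R)+C(R-r)^{-q_1-2}\int_{U_R}W^q\,d\sigma.$$
The lemma follows from \eqref{iter}.
\end{proof}

The next estimate follows \cite{BDM,Tr}.

\begin{lemma}\label{logest}
If \eqref{norm} holds, then $\int_{U_1}\log W\,d\sigma\le C(1+M)$.
\end{lemma}

\begin{proof}
Let $S=D_{3/2}\cap\{u>-1\}$. This set is covered by at most $M+2$ sets of the form $D_{3/2}\cap\{|u-t|<\frac32\}$. Apply \eqref{area}, and Lemma \ref{cacc2} with $q=0$, to the solutions $u-t$. We find
$$\int_S(1+\|a\|^2)\,d\sigma\le C(1+M).$$
Now test \eqref{maineq} with $\chi\min((u+1)_+,2)\log W$, where $\chi\in C_0^\infty(D_{3/2})$, $0\le\chi\le1$, and $\chi=1$ on $D_1$. This gives
$$\int_{U_1}(W-W^{-1})\log W\,dx\le C\int_S(|a|+\log W)\,dx\le C\int_S(\|a\|+1)\,d\sigma.$$
Since $W^{-1}\log W\le1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} for $n\ge2$]
Assume \eqref{norm}. By \eqref{area} we can divide $\sigma$ by a constant so that $U_2$ has measure at most $1$. Let $\|\cdot\|_{q,r}$ be the $L^q(U_r)$ norm for this measure.

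Apply Lemma \ref{sob2} to $f=\eta W^{q/2}$ and use Lemma \ref{cacc2}. For $0<q\le q_1$ and $\frac12\le r<R\le1$ we get
$$\|W\|_{\theta q,r}\le\big(C(R-r)^{-q_1-2}\big)^{1/q}\|W\|_{q,R}.$$
Iterate this, with geometrically decreasing gaps between the radii, until the exponent exceeds $q_1$. We obtain $\gamma=\gamma(n)$ such that
\begin{equation}\label{rh}
\|W\|_{q_1,r}\le\big(C(R-r)^{-\gamma}\big)^{1/q}\|W\|_{q,R},\qquad0<q\le q_1.
\end{equation}

We now use the argument of Bombieri and Giusti \cite{BG}. Let $\varphi(r)=\log_+\|W\|_{q_1,r}$. Let $M'=C(1+M)\ge1$ bound the integral in Lemma \ref{logest}. Fix $r<R$, and suppose that $\varphi=\varphi(R)>2M'$. Put
$$q=\varphi^{-1}\log(\varphi/2M')\in(0,1).$$
Split $U_R$ according to whether $\log W\le\varphi/2$. The inequalities of Chebyshev and H\"older give
$$\|W\|_{q,R}^q\le e^{q\varphi/2}+e^{q\varphi}(2M'/\varphi)^{1/2}=2e^{q\varphi/2}.$$
By \eqref{rh},
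$$\varphi(r)\le\varphi\,\Big(\frac12+\frac{\log(2C(R-r)^{-\gamma})}{\log(\varphi/2M')}\Big).$$
So either $\varphi(r)\le\frac34\varphi(R)$ or $\varphi(R)\le CM'(R-r)^{-4\gamma}$. The second alternative also holds when $\varphi(R)\le2M'$. Since $\varphi$ is nondecreasing, \eqref{iter} yields $\varphi(\frac34)\le CM'$.

Finally, $\Psi^{q_1}\le CW^{q_1}+\Psi^{q_1}\al^2$. So Lemma \ref{cacc2} gives
$$\int_{U_{1/2}}\Psi^{q_1+2}d\mu\le C\int_{U_{3/4}}W^{q_1}d\sigma\le e^{C(1+M)}.$$
As $q_1+2=s_*+1$, Proposition \ref{moser} gives $\Psi(0)\le e^{C(1+M)}$.
\end{proof}

\section{The gradient estimate for $n=1$}\label{S:n1}

By Proposition \ref{moser}, we must bound $\int\Psi^{4+\e}d\mu$ for some $\e>0$. We will integrate by parts against a weight $\zeta W^2$, where $\nz\log\zeta=2k\nz u+4\La$. We first regard $k>0$ and $\La\in\R^2$ as constants, subject to $|\La|\le C_0k$. Put
$$\la=\La\cdot\tau,\qquad V=Zu+\La\cdot J\nz u,\qquad y=\frac VW=\al+\la,\qquad P=\frac{\nz V}W=\beta+\la a+\nz\la.$$
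Note that $\nz y=P-ya$ and $\|\nz\la\|\le|\La||h|$. Define
\begin{gather*}
\D\xi=\Div\xi+\ip{2k\nz u+4\La+2a}\xi,\\
\G=y^2\|P\|^2+k^2(k^2+y^2)\big(k^2+y^2+\|a\|^2+|h|^2\big).
\end{gather*}

\begin{prop}\label{key}
There are constants $c,C,W_1>0$, depending only on $C_0$, and a field $\xi$, smooth in $x$ and polynomial in $(k,\La)$, such that
\begin{gather}
\D\xi\ge c\,\G-C\,\mathbf 1_{\{W\le W_1\}}k^4(k^2+|h|^2),\label{key1}\\
\|\xi\|\le C(k^2+y^2)\G^{1/2},\qquad\|\partial_k\xi\|+\|\partial_\La\xi\|\le Ck^{-2}\G.\label{key2}
\end{gather}
\end{prop}

We construct $\xi$ for $k=1$ and rescale at the end. Until then, constants depend only on $C_0$.

Let $\star$ be the rotation by a right angle for the metric $g$, defined by $g\star\xi=W^{-1}J\xi$. Then $\star\nz u=\tau$ and $\Div\star\nz f=-Zf/W$. Set
$$b=a+\nz u+\La,\qquad\bar P=P+y(\nz u+\La),\qquad A=b+y\tau,\qquad B=y\bar P.$$
At each point let $e_1=\nz u/\|\nz u\|$ and $e_2=\star e_1$. If $\nz u=0$, take for $e_1$ any unit vector. We denote components in this orthonormal frame by $A_1,A_2,B_1,B_2$. The frame is never differentiated. We also put
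$$\rho=1+|y|+\|a\|+|h|,\qquad\cR=(1+|y|)\rho,$$
so that $\G$ is comparable to $y^2\|P\|^2+\cR^2$. From the definitions and \eqref{hup},
\begin{equation}\label{errors}
\|\nz u-e_1\|+\|\tau-e_2\|+\|\La-\la e_2\|\le\frac CW,\qquad|h|+\|\nz\la\|\le\frac{C\rho}W.
\end{equation}
We write $\simeq$ for equality up to an error bounded by $CW^{-1}\cR\,\G^{1/2}$.

\begin{lemma}\label{table}
For each row of the following table, $\D\xi_i\simeq F_i$.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|l|l}
i&\xi_i&F_i\\ \hline
1&y^3(P+y\La)&3\|B\|^2-4y^2B_1+y^4+\la^3y^3\\
2&y^3\star b&3y(A_1B_2-A_2B_1)+2y^2B_1+3\la y^3A_1\\
3&y^2b&y^2\|A\|^2+2\ip AB-4yB_2-2y^2A_1+(1+3\la^2)y^2-3\la y^3\\
4&b+\nz u+(2y+\la)\tau&3\|A\|^2-2(y-\la)A_2-2y^2+1+6\la^2\\
5&\nz u&2A_1\\
6&y^2\nz u&2B_1\\
7&y^3\nz u&3yB_1-y^3A_1\\
8&y^2\tau&2B_2-y^3+3\la y^2
\end{array}
$$
\end{lemma}

\begin{proof}
Put $\D_0\omega=\Div\omega+2\ip\La\omega$. Since $\nz y=\bar P-yb$, for any field $\omega$ we have
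\begin{equation}\label{rule}
\D(y^j\omega)=y^j\D_0\omega+(2-j)y^j\ip b\omega+jy^{j-1}\ip{\bar P}\omega.
\end{equation}
By \eqref{errors}, the following hold up to errors of size $C\rho/W$:
$$b=A-ye_2,\qquad a+\al\tau=A-e_1-2\la e_2,\qquad\beta=\bar P-\la A-(y-\la)e_1+\la^2e_2.$$
Lemma \ref{identities} and the definition of $\star$ give
$$\Div b=|h|^2+\|a+\al\tau\|^2-2\ip\tau\beta-\al\la,\qquad\Div\star b=-\ip{\nz u}\beta-\al.$$
Consequently
\begin{align*}
\D_0\nz u&=O(1/W),\qquad\D_0\tau=3\la-y,\\
\D_0b&=\|A\|^2-2A_1+1+3\la^2-3\la y-2\ip{\bar P}\tau+O(\rho^2/W),\\
\D_0\star b&=3\la A_1-\ip{\bar P}{\nz u}+O(\rho/W).
\end{align*}
Inserting these in \eqref{rule} gives rows 2, 3 and 5--8. For row 4 we obtain
\begin{align*}
\D b&\simeq3\|A\|^2-2A_1-4yA_2+2y^2+1+3\la^2-3\la y-2\ip{\bar P}\tau,\\
\D(y\tau)&\simeq yA_2-2y^2+3\la y+\ip{\bar P}\tau,\qquad\D(\la\tau)\simeq\la(2A_2-3y+3\la).
\end{align*}
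The terms $\ip{\bar P}\tau$ cancel exactly in $\D\xi_4$, and row 4 follows.

For row 1 we compute without approximation. Let $\hat P=P+y\La$. Since $V=Zu+X_{J^T\La}u$, formula \eqref{id2} gives $LV=-\ip\La{2\beta-2\al a}+\al^2\la$. With \eqref{LDiv} and \eqref{id1} we get
\begin{align*}
\Div\hat P-\ip a{\hat P}&=LV+\ip\La{P-2ya}-y\al\la\\
&=-\ip\La P+2\ip\La{\nz\la}-\al\la^2.
\end{align*}
On the other hand,
$$\D(y^3\hat P)=y^3\big(\Div\hat P-\ip a{\hat P}\big)+y^3\ip{2\nz u+4\La}{\hat P}+3y^2\ip P{\hat P}.$$
Substitute $P=\hat P-y\La$ and $\al=y-\la$. The terms containing $\ip\La{\hat P}$ cancel. Since $\|\La\|^2-\la^2=W^{-2}|\La|^2$, we are left with
$$\D\xi_1=3\|y\hat P\|^2+2y^2\ip{\nz u}{y\hat P}+\la^3y^3+W^{-2}|\La|^2y^4+2y^3\ip\La{\nz\la}.$$
The last two terms are admissible errors, and $y\hat P=B-y^2\nz u$. This proves row 1.
\end{proof}

The next lemma is purely algebraic. Put $t=\la^3+\frac34\la$, so that $\la t\ge0$. Also put
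$$H=1+y^2+\|A\|^2,\qquad\G_0=\|B\|^2+(1+y^2)H.$$

\begin{lemma}\label{algebra}
There are $\delta,c>0$ such that, for all $A$, $B$, $y$ and all $|\la|\le C_0$,
$$F_1+\tfrac12F_2+(\tfrac34+\delta)F_3+(\tfrac38+\la t)F_4+\tfrac3{16}F_5+\tfrac34F_6+\tfrac32\la F_7+tF_8\ge c\,\G_0.$$
\end{lemma}

\begin{proof}
Write the left-hand side as $F+\la tF_4+\delta F_3$, and let $v=y^2-\frac32\la y$. Collecting terms, we find
\begin{align*}
F={}&(\tfrac34y^2+\tfrac98)\|A\|^2+3\|B\|^2+\tfrac32\ip AB+\tfrac32y(A_1B_2-A_2B_1)\\
&+(\tfrac38-\tfrac32y^2)A_1-\tfrac34(y-\la)A_2+(\tfrac32-3v)B_1+(2t-3y)B_2\\
&+v^2+3\la ty^2+\tfrac38+\tfrac94\la^2.
\end{align*}
Completing squares, first in $B$ and then in $yA$, gives $F=\Sigma+F'$, where
\begin{align*}
\Sigma={}&3\big(B_1+\tfrac14(A_1-yA_2)+\tfrac14-\tfrac v2\big)^2+3\big(B_2+\tfrac14(A_2+yA_1)+\tfrac t3-\tfrac y2\big)^2\\
&+\tfrac9{16}\big(yA_1-\tfrac49(\la^3+3\la)\big)^2+\tfrac9{16}\big(yA_2-\tfrac23v+\tfrac13\big)^2,\\
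F'={}&\tfrac{15}{16}\|A\|^2+(\la^3-\tfrac34\la)(y-\tfrac12A_2)+(\tfrac14+3\la t)y^2\\
&+\tfrac18+\tfrac94\la^2-\tfrac13t^2-\tfrac19(\la^3+3\la)^2.
\end{align*}
Since $|\la^3-\frac34\la|\le|t|$, the second term of $F'$ is at least $-\frac18y^2-\frac12\|A\|^2-\frac{17}8t^2$. Also
$$F_4\ge1+6\la^2-2y^2-\tfrac13(y-\la)^2\ge1+5\la^2-\tfrac52y^2.$$
Therefore
$$F'+\la tF_4\ge\tfrac18H+\Big[\tfrac94\la^2+\la t(1+5\la^2)-\tfrac52t^2-\tfrac19(\la^3+3\la)^2\Big].$$
The bracket equals $\frac{19}{32}\la^2+\frac13\la^4+\frac{43}{18}\la^6$, which is nonnegative. Hence $F+\la tF_4\ge\Sigma+\frac18H$.

The last square in $\Sigma$ gives $y^4\le C(\Sigma+H+y^2\|A\|^2)$. The first two squares then give the same bound for $\|B\|^2$. Thus
$$\Sigma+\tfrac1{16}H+y^2\|A\|^2\ge2c_1\G_0$$
for some $c_1>0$. Moreover,
$$F_3\ge y^2\|A\|^2-CH^{1/2}\G_0^{1/2}\ge y^2\|A\|^2-c_1\G_0-C'H.$$
For $\delta\le1$, the whole expression is therefore at least $(\frac1{16}-C'\delta)H+c_1\delta\G_0$. Choose $\delta$ small.
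\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Let $\xi_0$ be the combination of $\xi_1,\dots,\xi_8$ with the coefficients of Lemma \ref{algebra}. Only the coefficients of $\xi_4,\xi_7,\xi_8$ are nonconstant. These three fields have norm at most $C(1+|y|)\cR$. So, by \eqref{errors}, differentiating the coefficients produces admissible errors.

By \eqref{errors} we also have $\G\le C\G_0+CW^{-2}\cR^2$. Lemmas \ref{table} and \ref{algebra} and Young's inequality now give
$$\D\xi_0\ge c\,\G-CW^{-2}\cR^2.$$
The last term is absorbed by the first when $W$ exceeds a constant $W_0$. By \eqref{hlow}, for any $W'\ge1$,
\begin{equation}\label{bddW}
|y|+\|a\|\le C(W')(1+|h|)\qquad\text{on }\{W\le W'\}.
\end{equation}
Hence there are $c_2,C_2>0$ such that
\begin{equation}\label{xi0}
\D\xi_0\ge3c_2\G-C_2\mathbf 1_{\{W\le W_0\}}\big(y^2|h|^2+1+|h|^2\big).
\end{equation}

One more field removes the term $y^2|h|^2$. Choose a smooth $\vartheta\ge0$ with $\vartheta=C_2$ on $[1,W_0]$, with $\vartheta=0$ on $[W_1,\infty)$, and with $|s\vartheta'(s)|\le c_2$ for all $s$. This is possible when $W_1$ is large. We compute
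$$\D\big(\vartheta(W)y^2a\big)=\vartheta y^2\Div a+\vartheta y^2\ip{2\nz u+4\La}a+2\vartheta y\ip Pa+W\vartheta'y^2\|a\|^2.$$
By \eqref{id3}, $\Div a\ge|h|^2-2\|P\|-C(\|a\|+|h|)$. Using \eqref{bddW} with $W'=W_1$, we get
\begin{align*}
\D\big(\vartheta(W)y^2a\big)&\ge\vartheta y^2|h|^2-c_2\G-C\vartheta\,(|y|+\|a\|)\G^{1/2}\\
&\ge\vartheta y^2|h|^2-2c_2\G-C\mathbf 1_{\{W\le W_1\}}(1+|h|^2).
\end{align*}
Adding this to \eqref{xi0} proves \eqref{key1} for $k=1$, with $\xi=\xi_0+\vartheta(W)y^2a$.

For general $k$, assign degree $0$ to $\nz u,\tau,W$, degree $1$ to $\La,\la,y,a$, and degree $2$ to $P$. Every monomial of $\xi$ has degree at most $5$. Multiply it by the power of $k$ that makes its degree equal to $5$. The result is $k^5$ times the field constructed above for the solution $k\,u\circ\delta_{1/k}$ and the vector $\La/k$, composed with $\delta_k$. So \eqref{key1} holds for all $k$.

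By the same scaling, it is enough to check \eqref{key2} at $k=1$. The monomial $y^3P$ contains no factor $k$. All the other monomials are bounded by $C(1+y^2)\cR\le C\cR^2$. Finally, $|\partial_\La y|\le1$ and $\|\partial_\La P\|\le C(\|a\|+|h|)$. These facts give \eqref{key2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2} for $n=1$]
Assume \eqref{norm}. Constants now depend only on $M$. Fix a smooth $\psi\le2$ with $\psi=2$ on $D_1$ and $\psi=-M-1$ outside $D_2$. Put $\phi=u+\psi$. Then $\phi\le M+2$, the set $\{\phi>0\}$ lies in $D_2$, and $\phi\ge1$ on $U_1$. For $m\ge2M+30$ define, on $\{\phi>0\}$,
$$\zeta=\phi^m,\qquad k=\frac m{2\phi}\ge1,\qquad\La=\frac k2\nz\psi.$$
Then $\nz\log\zeta=2k\nz u+4\La$. With $C_0$ and $C$ independent of $m$, we have
\begin{equation}\label{slow}
|\La|\le C_0k,\qquad\|\nz k\|+\|\nz\La\|\le Ck^2/m.
\end{equation}

Evaluate $y$, $P$, $\G$ and $\xi$ at these variable values of $k$ and $\La$. In particular, the derivatives of $\La$ do not enter $P$. Let $\Theta=W(k^2+y^2)^{1/2}$. Then $\Theta\ge1$ and $c\Psi\le\Theta\le Ck\Psi$. By \eqref{slow},
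$$\|\nz\log\Theta\|=\frac{\|k^2a+yP+k\nz k+y\sum_i\tau_i\nz\La_i\|}{k^2+y^2}\le\frac{C\G^{1/2}}{k^2+y^2}.$$
Let $0<\e\le1$. By the chain rule, \eqref{key2} and \eqref{slow},
$$\Div\big(\zeta\Theta^\e W^2\xi\big)\ge\zeta\Theta^\e W^2\Big(\D\xi-C\big(\e+\tfrac1m\big)\G\Big),$$
where $\D\xi$ is computed with $k$ and $\La$ frozen. Fix $\e$ so small, and $m$ so large, that $C(\e+\frac1m)\le c/2$, with $c$ as in \eqref{key1}.

The field $\zeta\Theta^\e W^2\xi$, extended by zero, is $C^1$ and compactly supported. Integrating, and using \eqref{key1} and $\Theta^\e\le Ck\Psi$, we obtain
$$\int\zeta\Theta^\e W^2\G\,d\sigma\le C\int\zeta k^5\Psi\,(k^2+|h|^2)\,d\sigma.$$
Since $\G\ge c(1+\al^2)^2$, the left-hand side is at least $c\int\zeta\Psi^{4+\e}d\mu$. For the right-hand side, use Lemma \ref{cacc} with $q=\gamma=1$ and $\eta^2=\zeta k^5$. Here $\|\nz\eta\|\le Ck\eta$. We arrive at
$$\int\zeta\Psi^{4+\e}d\mu\le C\int\zeta k^7\Psi^3d\mu\le\frac12\int\zeta\Psi^4d\mu+C\int\zeta k^{28}d\mu.$$
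The last integral is bounded, because $m\ge28$ and $d\mu\le dx$. As $\Psi\ge1$, it follows that $\int_{U_1}\Psi^{4+\e}d\mu\le C$. Proposition \ref{moser} gives $\Psi(0)\le C(M)$.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{S:main}

We need a standard local bound.

\begin{lemma}\label{sup}
Let $u$ be a smooth solution of \eqref{maineq} in a Euclidean ball $D$, and let $K\subset D$ be compact. Then $\sup_K|u|\le C(K,D)(1+\int_D|u|)$.
\end{lemma}

\begin{proof}
Let $w=\max(|u|,1)$, $s\ge1$ and $0\le\eta\in C_0^\infty(D)$. Test the equation with $\eta\,(w^s-1)\operatorname{sgn}u$. Since $|\nz u|^2/W\ge|\nz u|-1$, we get
$$\int|\nz(\eta w^s)|\le\int w^s\big(2|\nz\eta|+s\eta\big).$$
The Sobolev inequality with $q=1$ and Moser's iteration, started at $s=1$, give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $u$ be a local minimizer. Take concentric Euclidean balls $D\Subset D'\Subset\Om$ such that the measure $|\nz u|$ does not charge $\partial D'$. Let $\varphi_j$ be mollifications of $u$ obtained by averaging left translates. Left translations commute with the $X_i$. So Jensen's inequality and lower semicontinuity give
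$$\varphi_j\to u\ \text{ in }L^1(D'),\qquad\A(\varphi_j,D')\to\A(u,D').$$

By Theorem \ref{known}, there is a smooth solution $u_j$ of \eqref{maineq} in $D$ with $u_j-\varphi_j\in W^{1,2}_0(D)$. Extend it by $\varphi_j$ outside $D$. With $f(\xi)=\sqrt{1+|\xi|^2}$, the equation gives
\begin{multline}\label{deficit}
\A(\varphi_j,D')-\A(u_j,D')\\
=\int_D\Big(f(\nz\varphi_j)-f(\nz u_j)-Df(\nz u_j)\cdot\nz(\varphi_j-u_j)\Big)dx\ge0.
\end{multline}
In particular, $u_j-\varphi_j$ is bounded in $W^{1,1}_0(D)$, and hence in $L^{Q/(Q-1)}(D)$. By Lemma \ref{sup} and Theorem \ref{main2}, $u_j$ and $\nz u_j$ are bounded on compact subsets of $D$, uniformly in $j$.

A subsequence of $u_j$ therefore converges locally uniformly in $D$. By equi-integrability it converges in $L^1(D')$, to a function $v$ that equals $u$ outside $D$. Minimality and lower semicontinuity give
$$\A(u,D')\le\A(v,D')\le\liminf\A(u_j,D').$$
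Thus the quantity in \eqref{deficit} tends to zero.

On a compact set $K\subset D$ the gradients $\nz u_j$ are uniformly bounded. So the integrand in \eqref{deficit} is at least $c_K\min(w_j,w_j^2)$ there, where $w_j=|\nz(\varphi_j-u_j)|$. It follows that $w_j\to0$ in $L^1_{loc}(D)$. Hence $\nz u$ is the distributional limit of $\nz u_j$, and it is locally bounded in $D$. The minimizer $u$ is then a weak solution of \eqref{maineq} with locally bounded horizontal gradient. By Theorem \ref{known}(i) it is smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dirichlet}]
Let $u,v\in C^\infty(\Om)\cap C(\overline\Om)$ be solutions, and let $t>\max_{\partial\Om}(u-v)$. Test the difference of their equations with $(u-v-t)_+$. Strict monotonicity shows that this function vanishes. This proves the comparison principle, and with it uniqueness.

Take smooth functions $\varphi_j$ converging to $\varphi$ uniformly on $\partial\Om$, and let $u_j$ be the solutions given by Theorem \ref{known}(ii). The function $u_j-\varphi_j$, extended by zero, has bounded horizontal gradient. So $u_j$ is continuous on $\overline\Om$ and equals $\varphi_j$ on $\partial\Om$. By comparison, the $u_j$ converge uniformly on $\overline\Om$. By Theorems \ref{main2} and \ref{known}(i), the gradients $\nz u_j$ converge locally uniformly in $\Om$. The limit is the required solution.
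\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
By Theorem \ref{main1}, $u$ is smooth. For each $x_0$, Theorem \ref{main2} applies with $M=|C|+1$ once $r$ is large. So $\nz u$ is bounded on $\Hn$. Letting $r\to\infty$ in Theorem \ref{known}(i) shows that $\nz u$ is constant. Then $Zu=[X_1,X_{n+1}]u=0$, and $u$ is an affine function of $x'$.
\end{proof}

\end{document}
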